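\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage{float,algorithm,algorithmic}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\one{\mathbf{1}}
\def\vp{\varphi}
\newcommand{\br}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]

\title{Convergence of the Takizuka--Abe and Nanbu particle systems to the Landau--Coulomb equation: optimal rates, uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the binary collision algorithms of Takizuka--Abe and Nanbu, and the spherical Brownian motion scheme, converge to the spatially homogeneous Landau equation with the unregularized Coulomb kernel. With $N$ particles and time step $\tau$, the root mean square error of a smooth observable is at most $C(\tau+N^{-1/2})$. The bound is uniform in time and requires no relation between $N$ and $\tau$. Neither exponent can be improved. The initial density may be far from equilibrium and may vanish on open sets. The proof controls the collisions of very small relative speed by time reversal, and combines this with a law of large numbers on mesoscopic velocity scales. In particular, molecular chaos holds for all times for these algorithms, which cost $O(N)$ operations per step.
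\end{abstract}

\section{Introduction}

This paper concerns particle approximations of the Landau equation with Coulomb interaction,
\begin{equation}\label{eq:landau}
\partial_t f=Q(f,f):=\nabla\cdot\int_{\R^3}A(v-w)\big(f(w)\nabla f(v)-f(v)\nabla f(w)\big)\,dw .
\end{equation}
Here $f(t,\cdot)$ is a probability density on the velocity space $\R^3$, and with $\hat z=z/|z|$,
\[
A(z)=|z|^{-1}(I-\hat z\otimes\hat z),\qquad K(z):=\nabla\cdot A(z)=-2z/|z|^3 .
\]
Equivalently, $Q(f,f)=(A*f):\nabla^2f+8\pi f^2$. The equation describes collisions in a plasma. Guillen and Silvestre \cite{GS} proved that its solutions do not blow up.

Its derivation from stochastic particles has mostly been studied for Kac's conservative diffusion \cite{MPS}, in which all pairs interact at all times. Propagation of chaos in the Coulomb case was proved by Feng and Wang \cite{FW1} and by Tabary \cite{Tab}, and for a jump process in the grazing limit by Du \cite{Du}. Recently Feng and Wang \cite{FW2} obtained rates by relative entropy. Under bounds on the derivatives of $\log f_0$, they bound the $L^1$ error of fixed marginals by $CN^{-1/2}e^{Ct\sqrt{\log N}}$, and uniformly in time by $C\exp(-c(\log N)^{1/5})$.

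Kac's diffusion costs $O(N^2)$ operations per time step. The standard collision methods in particle-in-cell codes are instead those of Takizuka and Abe \cite{TA} and Nanbu \cite{Nan}. They cost $O(N)$ per step, conserve momentum and energy exactly, and have the following form.

\begin{algorithm}[H]
\floatname{algorithm}{Particle system}
\caption{Randomly paired Coulomb collisions}\label{alg}
\begin{algorithmic}[1]
\STATE Fix an even $N$ and $\tau\in(0,1]$, and put $t_n=n\tau$. Sample $V_0^1,\dots,V_0^N$ independently from $f_0$.
\STATE At step $n$, draw a uniform perfect matching $\pi_n$ of $\{1,\dots,N\}$, independent of the past.
\STATE For each pair, with velocities $(v,w)$, put $z=v-w$ and $s=4\tau/|z|^3$. Independently draw an angle $\theta\in[0,\pi]$ with density $\beta_s$ and a uniform azimuth. Turn $z$ through these angles to obtain $z'$.
\STATE The velocities of the pair in $V_{n+1}$ are $(v+h,w-h)$, where $h=(z'-z)/2$. If $z=0$, then $h=0$.
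\end{algorithmic}
\end{algorithm}

The three main choices of $\beta_s$ are the following.
\begin{itemize}
\item \emph{Takizuka--Abe:} $\tan(\theta/2)=\sqrt s\,|Z|$, where $Z$ is a standard Gaussian variable.
\item \emph{Nanbu:} $\beta_s(\theta)\propto e^{\kappa\cos\theta}\sin\theta$, where $\coth\kappa-1/\kappa=e^{-2s}$.
\item \emph{Spherical Brownian motion (SBM)} \cite{DLXY}: $\hat z'$ is drawn from the heat kernel $e^{s\Delta_{S^2}}(\hat z,\cdot)$.
\end{itemize}

Our starting point is the work of Du and Li \cite{DL}. They derived a randomly paired system from grazing collisions and proved its convergence, at rate $\sqrt\tau+N^{-1/2}$, for bounded, smooth and uniformly elliptic kernels. They left open the error for the true Landau equation, and molecular chaos for models with actual collisions. The SBM scheme is the conservative version of their system. Carrillo, Huang and Li \cite{CHL} proved that it converges on finite time intervals for Maxwellian molecules, where $s$ does not depend on $z$.

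For the Coulomb kernel we know of no convergence proof for any of the three schemes. Even the order in $\tau$ has been unclear. Bobylev and Nanbu \cite{BN} derived Nanbu's method as a formal first order approximation. The consistency estimate of Bobylev and Potapenko \cite{BP} is of order $\sqrt\tau$, and the experiments in \cite{WLC} suggested an order near $1/2$. Fractional errors caused by small relative speeds are studied in \cite{Zhu}.

We prove that, for all three schemes and all smooth data with Gaussian decay,
\[
\sup_{n\ge0}\bigg(\E\Big|\frac1N\sum_{i=1}^N\psi(V_n^i)-\int\psi f(t_n)\Big|^2\bigg)^{1/2}\le C\|\psi\|_{C^6}\Big(\tau+\frac1{\sqrt N}\Big),
\]
and that this order is optimal.

Let us explain the main idea. The drift of an observable is a sum over pairs of a kernel of size $\min(|z|^{-1},|z|^2/\tau)$. An estimate uniform in $\tau$ therefore seems to require information on pairs much closer than the typical distance $N^{-1/3}$. However, the change of an observable in a collision is odd under time reversal, and the chain is reversible for Lebesgue measure. In the stationary chain, the total effect of close collisions is thus essentially the difference of a forward and a backward martingale. This is a discrete form of the Lyons--Zheng decomposition \cite{LZ}. The variances of these martingales involve $|z|$ in place of $|z|^{-1}$, which is the gain behind Villani's $H$-solutions \cite{Vil}. They are so small that we can afford the factor $e^{CN}$ needed to pass from the stationary law to the true one, as in the theory of hydrodynamic limits \cite{KL}.

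The other collisions are treated by testing against the backward linearized Landau equation. This gives a self-improving pointwise bound on the mollified empirical measure. Mollified empirical measures and density bounds on a discrete scale have earlier uses in mean-field theory; see \cite{Oel,HJ}.

Section~\ref{sec:step} studies a single collision. Section~\ref{sec:main} states the main results and proves the error bounds from several auxiliary estimates. Those on the limit equation are proved in Section~\ref{sec:pde}, and those on the particles in Section~\ref{sec:particles}. Section~\ref{sec:loose} contains the remaining arguments, including optimality, and Section~\ref{sec:concl} concludes.

\section{The collision step and its consistency}\label{sec:step}

We write $\br v=(1+|v|^2)^{1/2}$, $\br{\mu,\vp}=\int\vp\,d\mu$, $z=v-w$ and $\bar v=(v+w)/2$. The notation $X\lesssim Y$ means $X\le CY$. Constants may depend on $f_0$ and $\beta$. They never depend on $N$, $\tau$, the time, or the parameters $x,\delta,\rho$ below. The letter $m$ denotes an absolute exponent in a polynomial weight, and may increase from line to line.

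\subsection{The scattering law}

\begin{assumption}\label{ass:beta}
The map $s\mapsto\beta_s\in L^1(0,\pi)$ is $C^3$, and:
\begin{enumerate}[(a)]
\item $\E(1-\cos\theta)=2s+O(s^2)$ as $s\to0$;
\item $\sup_{s>0}\int_0^\pi(1+\theta^2/s)^p\,|(s\partial_s)^j\beta_s(\theta)|\,d\theta<\infty$ for all $p\ge0$ and $0\le j\le3$;
\item $\E\sin^2\theta\gtrsim\min(s,s^{-2/3})$.
\end{enumerate}
\end{assumption}

The three schemes satisfy this assumption; see Section~\ref{sec:verify}. Put $\lambda(z)=\min(|z|^{-1},|z|^2/\tau)$. Since $|h|=|z|\sin(\theta/2)$, condition (b) gives
\begin{equation}\label{eq:hmom}
\E|h|^p\le C_p(\tau\lambda)^{p/2},\qquad \tau\lambda\le\tau^{2/3}.
\end{equation}
Moreover $h=\frac12(\cos\theta-1)z+\frac12|z|\sin\theta\,\mathbf e$, where $\mathbf e$ is a uniform unit vector orthogonal to $z$. Hence (a) and (b) give
\begin{equation}\label{eq:hmatch}
|z|\,|\E h-2\tau K|+|\E h^{\otimes2}-2\tau A|\lesssim\tau\min(|z|^{-1},\tau|z|^{-4}),\qquad
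|\E h^{\otimes3}|\lesssim\frac{(\tau\lambda)^2}{|z|}.
\end{equation}

For a test function $\vp$ define
\begin{gather*}
\xi^\vp=\vp(v+h)+\vp(w-h)-\vp(v)-\vp(w),\qquad L_\tau\vp(v,w)=\tau^{-1}\E\xi^\vp,\\
L_0\vp(v,w)=A(z):\big(\nabla^2\vp(v)+\nabla^2\vp(w)\big)+2K(z)\cdot\big(\nabla\vp(v)-\nabla\vp(w)\big).
\end{gather*}
All three vanish on the collision invariants, that is, on the span of $1,v,|v|^2$. The weak form of \eqref{eq:landau} is $\frac d{dt}\br{f,\vp}=\frac12\br{f\otimes f,L_0\vp}$. Let $[\vp]_j$ be the supremum of $|\nabla^j\vp|$ on the ball with diameter $[v,w]$. By Taylor's formula, \eqref{eq:hmom} and \eqref{eq:hmatch},
\begin{equation}\label{eq:basic}
\begin{gathered}
|\xi^\vp|\le|h||z|[\vp]_2,\qquad |L_\tau\vp|\lesssim\lambda[\vp]_2,\\
|(L_\tau-L_0)\vp|\lesssim\tau|z|^{-2}\big([\vp]_2+[\vp]_3+[\vp]_4\big)\quad\text{if }|z|\ge1 .
\end{gathered}
\end{equation}

\subsection{Concentrated test functions}

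Given $x\in\R^3$ and $\rho\in(0,1]$, put
\[
\omega_\rho(v)=1+(\rho+|v-x|)^{-3},\qquad W(v,w)=\br v^m\br w^m\big(\omega_\rho(v)+\omega_\rho(w)\big).
\]

\begin{lemma}\label{lem:kernel}
Suppose that $\tau\le\rho^2$ and $|\nabla^j\vp|\le\rho^{-j}\br v^m\omega_\rho$ for $j\le5$. Write $\xi=\xi^\vp$.
\begin{enumerate}[(i)]
\item If $|z|\le2\rho$, then $\E\xi^2\lesssim\tau|z|\rho^{-4}W^2$ and $|L_\tau\vp|\lesssim\lambda\rho^{-2}W$.
\item For all $z$, $\E\xi^2\lesssim\tau\rho^{-2}\big(1+(\rho+|z|)^{-3}\big)W^2$.
\item If $i,j\le1$, or if $\rho=1$ and $i+j\le3$, then
\[
|\nabla_v^i\nabla_w^jL_\tau\vp|\lesssim(1+\tau\rho^{-3})\rho^{-3}\lambda\,(1+|z|^{-i-j})\,W .
\]
\item For $i\le1$, $|(\nabla_v+\nabla_w)^i(L_\tau-L_0)\vp|\lesssim\rho^{-2-i}e(z)W$, where
\[
\int e(z)\br z^{-4}dz\lesssim\tau^{2/3}+\tau\rho^{-2}+\tau^{7/3}\rho^{-5}.
\]
\item If $F(v,w)=F(w,v)$ is a Schwartz function, then
\[
|\br{F,(L_\tau-L_0)\vp}|\lesssim\tau\rho^{-4}\log(2/\rho)\,\|F\|,
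\]
where $\|\cdot\|$ is a fixed Schwartz seminorm. This uses only four derivatives of $\vp$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use
\[
\omega_\rho(v+y)\le(1+|y|/\rho)^3\omega_\rho(v),\qquad |\nabla\vp(v)-\nabla\vp(w)|\lesssim|z|\rho^{-2}W .
\]
The second bound follows from the first if $|z|\le\rho$, and is immediate otherwise.

Part (i) follows from \eqref{eq:basic}, and implies (ii) for $|z|\le\rho$. For $|z|\ge\rho$, use $|\xi|\lesssim(|h|/\rho)(1+|h|/\rho)^2W$, which gives $\E\xi^2\lesssim\tau\rho^{-2}(\lambda+\lambda^3)W^2$.

For (iii), write
\[
L_\tau\vp=K_\tau(z)\cdot(\nabla\vp(v)-\nabla\vp(w))+R(v,z)+R(w,-z),
\]
where $K_\tau=\E h/\tau$, $R(v,z)=\E T(h)/\tau$ and $T(h)=\vp(v+h)-\vp(v)-h\cdot\nabla\vp(v)$. By (b), $|\nabla^jK_\tau|\lesssim\lambda|z|^{-1-j}$, which handles the first term. Near a given $z$, measure the azimuth in a smooth orthonormal frame depending on $\hat z$. At fixed angles, $|\nabla_z^jh|\lesssim|h||z|^{-j}$. Also $|\nabla_z^js|\lesssim s|z|^{-j}$, and
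\[
|h|^j|\nabla^jT(h)|\lesssim|h|^2\sup_{[v,v+h]}|\nabla^2\vp|\qquad(j\le2).
\]
Differentiate under the integral over the angles. By (b), \eqref{eq:hmom} also holds with $|(s\partial_s)^j\beta_s|$ in place of $\beta_s$. Hence
\[
|\nabla_v^i\nabla_z^jR|\lesssim\tau^{-1}\big(\tau\lambda+(\tau\lambda)^{5/2}\rho^{-3}\big)|z|^{-j}\rho^{-2-i}W
\le(1+\tau\rho^{-3})\lambda|z|^{-j}\rho^{-2-i}W .
\]
For $j=3$ there is an additional term $|h|^3|\nabla^3\vp(v+h)|$, which obeys the same bound when $\rho=1$. The operator $\nabla_v\nabla_w$ puts at most one derivative on the first argument of $R$. This proves (iii).

For (iv), note that $\nabla_v+\nabla_w$ falls only on $\vp$. Expand $\xi$ to third order in $h$. The remainder is $O(|h|^4(1+|h|/\rho)^3\rho^{-4}W)$. By \eqref{eq:hmom} and \eqref{eq:hmatch}, we may take
\[
e(z)=\min(|z|^{-1},\tau|z|^{-4})+\tau\lambda^2\rho^{-2}+\tau^{5/2}\lambda^{7/2}\rho^{-5}.
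\]
Here the cubic term was absorbed using $|z|^{-1}\rho^{-1}\le|z|^{-2}+\rho^{-2}$. The integral bound follows by splitting at $|z|=\tau^{1/3}$.

For (v), both $L_\tau\vp$ and $L_0\vp=4|z|^{-3}\Delta_{\hat z}(\vp(v)+\vp(w))$ have mean zero in $\hat z$ at fixed $\bar v$ and $|z|$. On $\{|z|\le1\}$ we may therefore replace $F(v,w)$ by $F(v,w)-F(\bar v,\bar v)$. By symmetry this is $O(|z|^2)$, with rapid decay in $\bar v$. Finally, $\int e(z)\min(|z|^2,1)\br z^{-4}dz\lesssim\tau\rho^{-2}$ and $\int\omega_\rho\br v^{-4}\lesssim\log(2/\rho)$.
\end{proof}

For $\rho=1$, averaging over the partner alone gives the fractional bound $\tau^{2/3}$ in (iv). The symmetry used in (v) restores first order.

\section{Approximation error and propagation of chaos}\label{sec:main}

\subsection{Assumptions, main results and discussion}

\begin{assumption}\label{ass:f0}
The probability density $f_0$ is smooth, and for some $\alpha_0>0$ the functions $e^{\alpha_0|v|^2}\nabla^jf_0$, $j\ge0$, are bounded.
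\end{assumption}

Compactly supported data and finite mixtures of anisotropic Gaussians are allowed. Assumptions \ref{ass:beta} and \ref{ass:f0} are in force from now on. Let $f$ be the global smooth solution of \eqref{eq:landau}, and let $M$ be the Maxwellian with the same mass, momentum and energy. For Particle system~\ref{alg}, put
\[
\mu_n=\frac1N\sum_{i=1}^N\delta_{V_n^i},\qquad f_n=f(t_n),\qquad\nu_n=\mu_n-f_n .
\]

\begin{theorem}\label{thm:main}
There is $C=C(f_0,\beta)$ such that, for all even $N$, all $\tau\in(0,1]$ and all $\psi\in C_b^6(\R^3)$,
\begin{equation}\label{eq:main}
\sup_{n\ge0}\big(\E|\br{\nu_n,\psi}|^2\big)^{1/2}\le C\|\psi\|_{C^6}\big(\tau+N^{-1/2}\big).
\end{equation}
Consequently $\sup_n\E\|\nu_n\|_{H^{-8}}^2\le C(\tau^2+N^{-1})$. Moreover, if $j\le N$ and $\|\psi_i\|_{C^6}\le1$, then
\begin{equation}\label{eq:chaos}
\sup_{n\ge0}\Big|\E\prod_{i=1}^j\psi_i(V_n^i)-\prod_{i=1}^j\br{f_n,\psi_i}\Big|\le Cj\big(\tau+N^{-1/2}\big).
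\end{equation}
\end{theorem}

The main step is a pointwise bound for the reconstructed density. Let $\chi_\delta$ be the centered Gaussian density with covariance $\delta^2I$, and put
\begin{equation}\label{eq:ell}
\ell=\max(\tau^{9/20},N^{-3/10}),\qquad\text{so that}\quad\tau\le\ell^{20/9},\quad N^{-1}\le\ell^{10/3}.
\end{equation}
An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-C_DN^{-D}$ for every $D$, uniformly in $\tau$ and the other parameters.

\begin{theorem}\label{thm:local}
With overwhelming probability,
\[
\|\chi_\delta*\nu_n\|_{L^\infty}\le C\ell^{8/7}/\delta\qquad\text{for all }\delta\in[\ell,1]\text{ and all }t_n\le N^5 .
\]
\end{theorem}

The term $N^{-1/2}$ in \eqref{eq:main} is already present at $n=0$. The term $\tau$ is also necessary, for every admissible scattering law.

\begin{theorem}\label{thm:sharp}
For every $\beta$ satisfying Assumption~\ref{ass:beta}, there are $f_0$ satisfying Assumption~\ref{ass:f0}, $\psi\in C_c^\infty$, numbers $t,c>0$ and a sequence $\tau\to0$ along which
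\[
|\E\br{\nu_{\lfloor t/\tau\rfloor},\psi}|\ge c\tau\qquad\text{for all even }N\ge\tau^{-2}.
\]
\end{theorem}

\subsection*{Discussion of molecular chaos}

Estimate \eqref{eq:chaos} gives chaos in Kac's sense along any sequence $N\to\infty$, $\tau\to0$, and the bound does not deteriorate with time. It thus derives the Landau--Coulomb equation from a model with elastic binary collisions. Numerically, accuracy $\varepsilon$ costs $O(\varepsilon^{-3})$ operations per unit time, however long the run. The estimate concerns observables. We do not claim a relative entropy bound of the kind proved in \cite{DL,FW2} for other systems.

\subsection{Proof of the error bounds}

We first state the auxiliary results. The adjoint of the linearized Landau operator is
\[
\cA_t\vp(v)=\int L_0\vp(v,w)f(t,w)\,dw .
\]

\begin{proposition}\label{pro:dual}
Let $t_*\ge0$. Let either $\psi=\chi_\delta(\cdot-x)$ with $\delta\in(0,1]$, or $\|\psi\|_{C^6}\le1$ and $\delta=1$. Let $\vp$ solve $\partial_t\vp+\cA_t\vp=0$ on $[0,t_*]$ with $\vp(t_*)=\psi$. Put $u=t_*-t$ and $\rho=\min(1,\delta+\sqrt u)$. Then $\vp=p+g$, where $p(t)$ is a collision invariant with bounded coefficients, and for an absolute exponent $m_0$,
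\begin{align*}
|\nabla^jg|&\lesssim\br u^{-2}\rho^{-j}\br v^{m_0}\omega_\rho&&(j\le5),\\
|\nabla^j\partial_t^i\vp|&\lesssim\br u^{-2}\rho^{-j-2i}\br v^{m_0}\omega_\rho&&(i\ge1,\ j+2i\le5).
\end{align*}
The bounds for $\partial_t\vp$ also hold for $(\partial_{t'}\cA_{t'})\vp(t)$, uniformly in $t'$.
\end{proposition}

Let $\Xi(v,w,h)$ be invariant under $(v,w,h)\mapsto(w,v,-h)$. Let $S_k(\Xi)$ be $1/N$ times the sum of $\Xi$ over the collisions of step $k$. Write $\E_V$ for the expectation over one collision of a uniformly chosen pair in the configuration $V$. Then
\[
\br{\mu_{k+1}-\mu_k,\vp}=S_k(\xi^\vp),\qquad\E[S_k(\Xi)\mid V_k]=\tfrac12\E_{V_k}\Xi .
\]
In the next two lemmas, $\cG_k\subset\R^{3N}$ are arbitrary Borel sets, $\bar n=\inf\{k:V_k\notin\cG_k\}$, the numbers $\gamma_k$ are deterministic, and $\Gamma=\sum_k\gamma_k$.

\begin{lemma}\label{lem:bern}
Suppose that for $k<n_*$ and $V\in\cG_k$ we have $\E_V\Xi_k^2\le\gamma_k$, and $|\Xi_k|\le B$ for every collision possible in $V$. Put $X_k=\one_{\cG_k}(V_k)\big(S_k(\Xi_k)-\frac12\E_{V_k}\Xi_k\big)$. For any law of $V_0$ and any $y>0$,
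\[
\P\bigg(\max_{n\le n_*}\Big|\sum_{k<n}X_k\Big|>C\sqrt{\frac{\Gamma y}N}+\frac{CBy}N\bigg)\le2e^{-y},
\qquad\E\Big|\sum_{k<n_*}X_k\Big|^2\le\frac{2\Gamma}N .
\]
\end{lemma}

The next lemma handles close collisions. Its sum is not compensated, and yet no bound on the drift is assumed.

\begin{lemma}\label{lem:reversal}
Let $\zeta\in[0,1]$ be a function of $\bar v$ and $|z|$, and let $\vp_0,\dots,\vp_{n_*}$ be deterministic. Suppose that
\[
\sup|\zeta\xi^{\vp_0}|+\sum_{k<n_*}\sup|\zeta\xi^{\vp_{k+1}-\vp_k}|\le B,
\]
and that $\E_V(\zeta\xi^{\vp_j})^2\le\gamma_k$ whenever $V\in\cG_k$, $j\in\{k,k+1\}$ and $j\le n_*$. Then w.o.p.
\[
\max_{n\le n_*\wedge\bar n}\Big|\sum_{k<n}S_k(\zeta\xi^{\vp_{k+1}})\Big|\lesssim\sqrt\Gamma+B .
\]
\end{lemma}

\begin{proposition}\label{pro:mom}
Let $Y_q(V)=\frac1N\sum_i\br{V^i}^q$. For each $q\ge2$ there is $\Lambda_q$ such that w.o.p. $Y_q(V_n)\le\Lambda_q$ for all $t_n\le N^5$.
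\end{proposition}

\begin{proposition}\label{pro:mix}
If $t_n\ge N^5$, then $\E|\br{\mu_n-M,\psi}|^2\lesssim\|\psi\|_{C^1}^2/N$.
\end{proposition}

Let $q$ be large; it will be fixed at the end. Let $\mathbb D=\{\ell,2\ell,4\ell,\dots\}\cap(0,1]$. For a configuration $V$ with empirical measure $\mu$, we now set
\[
V\in\cG_k\iff Y_q(V)\le\Lambda_q\ \text{ and }\ \|\chi_\delta*(\mu-f_k)\|_{L^\infty}\le\ell/\delta\ \text{ for all }\delta\in\mathbb D .
\]
We write $X\prec Y$ if $X\le C_q\ell^{-C'/q}Y$ with $C'$ independent of $q$. Thus $\log(2/\ell)\prec1$ and $N^{-1+m/q}\prec\ell^{10/3}$. A scalar or vector measure $\sigma$ is \emph{tame} if, for each fixed $m$,
\[
|\sigma|(B(y,\ell))\prec\ell^3\br y^{-m}\qquad\text{for all }y .
\]
Only finitely many values of $m$ will be used.

\begin{lemma}\label{lem:tame}
Let $V\in\cG_k$, $\nu=\mu-f_k$, $\nu^\flat=\chi_\ell*\nu$ and $\nu^\sharp=\nu-\nu^\flat$.
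\begin{enumerate}[(i)]
\item The measures $\mu$ and $f_k$ are tame, and $\nu^\sharp=\ell\,\nabla\cdot\sigma_1=\ell^2\Delta\sigma_2$ with $\sigma_1,\sigma_2$ tame.
\item If $\ell^2\le\alpha\le\ell$ and $\|\chi_\delta*\nu\|_{L^\infty}\le\alpha/\delta$ on $\mathbb D$, then $\nu^\flat=\alpha(\sigma_3+\nabla\cdot\sigma_4)$ with $\sigma_3,\sigma_4$ tame. In particular, $\nu$ itself has this form with $\alpha=\ell$.
\item If $\sigma,\sigma'\ge0$ are tame, $e\ge0$, $\rho\ge\ell$ and $p\in\{1,2\}$, then
\[
\iint e(v-w)W^p\,d\sigma\,d\sigma'\prec\rho^{3-3p}\int\Big(\sup_{B(z,2\ell)}e\Big)\br z^{-4}dz .
\]
If $\sigma'$ has density $f_k$ or $|\nabla f_k|$, the supremum may be replaced by $e(z)$.
\end{enumerate}
\end{lemma}

Since $\tau$ may be arbitrarily small, we cannot take a union bound over all steps. Call $n_*$ a \emph{grid index} if it is a multiple of $\lceil N^{-10}/\tau\rceil$ and $t_{n_*}\le N^5+1$. There are $O(N^{15})$ grid indices. Every $n$ with $t_n\le N^5$ satisfies $0\le t_{n_*}-t_n\le N^{-10}$ for one of them.

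\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that $\ell$ is small, since otherwise the claim is trivial.

\textbf{Step 1: The error identity.}
Take $\psi,\vp$ as in Proposition~\ref{pro:dual}, with $\delta\ge\ell$ and $t_*=t_{n_*}$. Put $\vp_k=\vp(t_k)$. For $r\in[0,\ell]$ let
\[
\zeta=\one\{|z|\le r\br{\bar v}^{-m_0}\}.
\]
Let $\eta(z)\in[0,1]$ be smooth and radial, equal to $0$ for $|z|\le\ell$ and to $1$ for $|z|\ge2\ell$, with $|\nabla^j\eta|\lesssim\ell^{-j}$. Put $J_k=S_k(\zeta\xi^{\vp_{k+1}})$. Let $X_k$ be as in Lemma~\ref{lem:bern} with $\Xi_k=(1-\zeta)\xi^{\vp_{k+1}}$. With $\iota=N/(N-1)$ and $G=L_\tau\vp_{k+1}$, we have for $k<\bar n$
\[
\br{\mu_{k+1}-\mu_k,\vp_{k+1}}=J_k+X_k+\tfrac{\iota\tau}2\br{\mu_k\otimes\mu_k,(1-\zeta)G}.
\]
Insert $\mu_k=f_k+\nu_k$ and sum. For $n\le n_*\wedge\bar n$ we obtain
\begin{equation}\label{eq:id}
\br{\nu_n,\vp_n}=\br{\nu_0,\vp_0}+\sum_{k<n}(X_k+J_k)+\tau\sum_{k<n}\big(I_k^1+I_k^2+I_k^3+I_k^4\big),
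\end{equation}
where
\begin{align*}
I_k^1&=\tfrac12\br{f_k\otimes f_k,(L_\tau-L_0)\vp_{k+1}}-\frac1\tau\int_{t_k}^{t_{k+1}}(t_{k+1}-t)\br{\partial_t^2f,\vp_{k+1}}\,dt,\\
I_k^2&=\br{\nu_k\otimes f_k,(L_\tau-L_0)\vp_{k+1}}+\br{\nu_k,\tau^{-1}(\vp_{k+1}-\vp_k)+\cA_{t_k}\vp_{k+1}},\\
I_k^3&=\tfrac12\br{\nu_k\otimes\nu_k,\eta G},\\
I_k^4&=\tfrac12\br{\mu_k\otimes\mu_k,[(\iota-1)\eta+\iota(1-\eta-\zeta)]G}-\tfrac12\br{(2\mu_k-f_k)\otimes f_k,(1-\eta)G}.
\end{align*}

\textbf{Step 2: Estimates of the terms.}
Let $u_k,\rho_k$ be the values of $u,\rho$ at $t_k$. Since $\tau\le\delta^2$, $\rho$ changes by a bounded factor in one step, and
\begin{equation}\label{eq:sums}
\tau\sum_k\br{u_k}^{-2}\rho_k^{-2}\prec1,\qquad\tau\sum_k\br{u_k}^{-2}\rho_k^{-j}\lesssim\delta^{2-j}\quad(j\ge3).
\end{equation}
Collision invariants do not contribute to $\xi$, $L_\tau$, $L_0$ or $\br{\partial_t^2f,\cdot}$. So Lemma~\ref{lem:kernel} applies to $\br{u_k}^2\vp_{k+1}$, up to a constant. Also, $f$ and its time derivatives are bounded in the Schwartz class (Lemma~\ref{lem:f}). We claim that for $k<\bar n$, with $\rho=\rho_k$,
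\begin{align}
\br{u_k}^2|I_k^1|&\lesssim\tau\rho^{-4}\log(2/\rho),\label{eq:I1}\\
\br{u_k}^2|I_k^2|&\prec\ell\,(\tau^{2/3}+\tau\rho^{-2}+\tau^{7/3}\rho^{-5})\rho^{-3},\label{eq:I2}\\
\br{u_k}^2|I_k^3|&\prec\ell^2(1+\tau\rho^{-3})\rho^{-3},\label{eq:I3}\\
\br{u_k}^2|I_k^4|&\prec\min(\ell^3/r,\ell^5/\tau)\rho^{-2}+N^{-1}(1+\tau\rho^{-3})\rho^{-3}.\label{eq:I4}
\end{align}
Estimate \eqref{eq:I1} follows from Lemma~\ref{lem:kernel}(v). In the others, all integrals are evaluated by Lemma~\ref{lem:tame}(iii).

For \eqref{eq:I2}, write $\nu_k=\ell(\sigma_3+\nabla\cdot\sigma_4)$ and integrate by parts. In the first term use
\[
\nabla_v\int H(v,w)f_k(w)\,dw=\int\big(f_k(\nabla_v+\nabla_w)H+H\nabla f_k\big)\,dw
\]
and Lemma~\ref{lem:kernel}(iv). In the second term, the test function and its gradient are $O(\tau\br{u_k}^{-2}\rho^{-5}\br v^m\omega_\rho)$ by Proposition~\ref{pro:dual}.

For \eqref{eq:I3}, use the same representation in both variables. The kernel $\eta G$ satisfies the bounds of Lemma~\ref{lem:kernel}(iii), and $\lambda(1+|z|^{-2})\lesssim1+(\ell+|z|)^{-3}$ on its support. The integral in $z$ costs only a logarithm.

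For \eqref{eq:I4}, the term with $\iota-1\le2/N$ is bounded by Lemma~\ref{lem:kernel}(iii), and the other two by Lemma~\ref{lem:kernel}(i). Where $1-\eta-\zeta\neq0$, we have $|z|\le2\ell$ and $\lambda\lesssim\br{\bar v}^{m_0}\min(1/r,\ell^2/\tau)$. In the last term we use $\int_{|z|\le2\ell}\lambda\,dz\lesssim\min(\ell^2,\ell^5/\tau)$.

Next consider $J_k$. Lemmas \ref{lem:kernel}(i) and \ref{lem:tame}(iii) allow us to take $\gamma_k\prec\tau\br{u_k}^{-4}r\ell^3\rho_k^{-7}$. By \eqref{eq:basic} and Proposition~\ref{pro:dual},
\[
|\zeta\xi^{\vp_0}|\lesssim r^2\delta^{-5},\qquad|\zeta\xi^{\vp_{k+1}-\vp_k}|\lesssim\tau\br{u_k}^{-2}r^2\rho_k^{-7}.
\]
Thus Lemma~\ref{lem:reversal} gives, w.o.p. and for all $n\le n_*\wedge\bar n$,
\begin{equation}\label{eq:J}
\Big|\sum_{k<n}J_k\Big|\prec(r\ell^3\delta^{-5})^{1/2}+r^2\delta^{-5}.
\end{equation}

For $X_k$, Lemma~\ref{lem:kernel}(ii) gives $\gamma_k\prec\tau\br{u_k}^{-4}\rho_k^{-5}$, so $\Gamma\prec\delta^{-3}$. On $\cG_k$ all speeds are $O(N^{1/q})$, so $B\lesssim N^{m/q}\delta^{-3}$. We apply Lemma~\ref{lem:bern} with $y=N^{1/q}$. For the initial term, $\int|\vp_0|^pf_0\le C_p\delta^{3-3p}$ for $p\ge2$, and $N\delta^3\ge1$. Rosenthal's inequality bounds the $L^p(\P)$ norm of $\br{\nu_0,\vp_0}$ by $C_p(N\delta^3)^{-1/2}$. Hence w.o.p.
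\begin{equation}\label{eq:X}
|\br{\nu_0,\vp_0}|+\max_{n\le n_*}\Big|\sum_{k<n}X_k\Big|\prec\ell^{5/3}\delta^{-3/2}\le\ell^{7/6}/\delta .
\end{equation}

\textbf{Step 3: Closing the bootstrap.}
Take $\psi=\chi_\delta(\cdot-x)$ and $r=\ell^{5/3}\delta$. By \eqref{eq:sums}, the bound \eqref{eq:J} and the sum of the first term in \eqref{eq:I4} are both $\prec\ell^{4/3}/\delta$. By \eqref{eq:ell} and $\rho\ge\ell$,
\[
\tau\rho^{-2}\le\ell^{2/9},\qquad\tau^{7/3}\rho^{-5}\le\ell^{5/27}.
\]
So all other terms in \eqref{eq:I1}--\eqref{eq:I4} are $\prec\ell^{7/6}\rho^{-3}$. Therefore, w.o.p.,
\[
|\br{\nu_n,\vp_n}|\prec\ell^{7/6}/\delta\qquad\text{for all }n\le n_*\wedge\bar n .
\]
Take a union bound over the grid indices $n_*$, over $\delta\in\mathbb D$, and over $x$ in an $N^{-10}$-net of $B(0,N)$. Intersect with the event of Proposition~\ref{pro:mom}. Replacing $\vp_n$ by $\psi$, and moving $x$ off the net, costs $O(N^{-10}\delta^{-5})$. For $|x|\ge N$ the moment bound gives $|\chi_\delta*\nu_n(x)|\lesssim\delta^{-3}N^{-q}$. Both errors are negligible.

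Since $7/6>8/7$, for large $q$ and small $\ell$ we obtain w.o.p.
\begin{equation}\label{eq:improved}
\|\chi_\delta*\nu_n\|_{L^\infty}\le\ell^{8/7}/\delta\qquad(\delta\in\mathbb D,\ n\le\bar n,\ t_n\le N^5).
\end{equation}
If $t_{\bar n}\le N^5$, this and the moment bound would give $V_{\bar n}\in\cG_{\bar n}$, a contradiction. Hence $t_{\bar n}>N^5$ w.o.p. The other values of $\delta$ follow by convolving with a Gaussian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Again we may assume that $\ell$ is small. For $t_n\ge N^5$, use Proposition~\ref{pro:mix} and the bound $\|f(t)-M\|_{L^1}\lesssim\br t^{-1}$ of Lemma~\ref{lem:f}.

Let $t_n\le N^5$ and $\|\psi\|_{C^6}\le1$. We use \eqref{eq:id} with $n_*=n$ and $\delta=\rho=1$, on the event where $t_{\bar n}>N^5$ and \eqref{eq:improved} holds. If $\ell=N^{-3/10}$, take $r=\ell$. Otherwise take $r=0$, so that $J_k=0$. By \eqref{eq:I2}, \eqref{eq:I4} and \eqref{eq:J}, the total contribution of $I^2$, $I^4$ and $J$ is w.o.p.
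\[
\prec\ell\tau^{2/3}+N^{-3/5}+\tau^{5/4}.
\]
We improve the estimate of $I^3$. By symmetry,
\[
2I_k^3=\br{\nu_k^\flat\otimes\nu_k^\flat,\eta G}+\br{(\nu_k+\nu_k^\flat)\otimes\nu_k^\sharp,\eta G}.
\]
In the first term use Lemma~\ref{lem:tame}(ii) with $\alpha=\ell^{8/7}$. In the second use it with $\alpha=\ell$, together with $\nu_k^\sharp=\ell^2\Delta\sigma_2$. At most three derivatives fall on $\eta G$, so
\[
\br{u_k}^2|I_k^3|\prec\ell^{16/7}+\ell^3\int_{|z|\ge\ell}\lambda\,(1+|z|^{-3})\br z^{-4}dz
\lesssim\ell^{16/7}+\min(\ell^2,\ell^3\tau^{-1/3}).
\]
By \eqref{eq:ell}, all these contributions are $\prec\tau^{61/60}+N^{-3/5}$. We now fix $q$ large and obtain w.o.p.
\begin{equation}\label{eq:expansion}
\br{\nu_n,\psi}=Z_n+\tau\sum_{k<n}I_k^1+O(\tau^{1.01}+N^{-0.59}),\qquad Z_n:=\br{\nu_0,\vp_0}+\sum_{k<n}X_k .
\end{equation}
The sum of the $I_k^1$ is deterministic, and its contribution is $O(\tau)$ by \eqref{eq:I1}. On $\cG_k$, \eqref{eq:basic} and the moment bound give $\E_V\Xi_k^2\lesssim\tau\br{u_k}^{-4}$, with no loss in $\ell$. So $\E Z_n=0$ and $\E Z_n^2\lesssim1/N$ by Lemma~\ref{lem:bern}. On the exceptional event, $|\br{\nu_n,\psi}|\le2$. This proves \eqref{eq:main}.

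The $H^{-8}$ bound follows by taking $\psi=e^{iy\cdot v}$ and integrating against $\br y^{-16}dy$. By exchangeability, $\E\prod_i\psi_i(V_n^i)$ differs from $\E\prod_i\br{\mu_n,\psi_i}$ by at most $\min(2,j^2/N)$. This gives \eqref{eq:chaos}.
\end{proof}

\section{The Landau equation and its linearization}\label{sec:pde}

We first collect known properties of $f$. Put $\bar A=A*f$ and $\bar K=K*f$.

\begin{lemma}\label{lem:f}
The solution $f$ and each of its time derivatives are bounded in the Schwartz class, uniformly in $t\ge0$. Moreover, $f(t)\to M$ in that class, $\|f(t)-M\|_{L^1}\lesssim\br t^{-1}$, and $\bar A\gtrsim\br v^{-3}I$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{GS} there is a global smooth solution, with nonincreasing Fisher information. It is unique \cite{Fou}, and smooth with rapid decay up to $t=0$ by the local theory \cite{HST}. Its moments grow at most linearly, and its entropy relative to $M$ decays faster than any power of $t$ \cite[Lemma 8 and Theorem 2]{CDH}. By the Pinsker and Cauchy--Schwarz inequalities, $f-M$ decays faster than any power in every polynomially weighted $L^1$. The Fisher information bounds the $L^3$ norm. Together with the moments, this gives a uniform $L^\infty$ bound \cite{Sil,GS}. The lower bound on $\bar A$ is \cite[Lemma 3.1]{Sil}. These facts are also collected in \cite[Lemma 2.1]{FW2}.

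The derivatives follow by the usual bootstrap. The matrix $\bar A$ is bounded and Lipschitz in $v$, and by the equation H\"older continuous in $t$. Also, $\nabla^{j+1}\bar A$ is bounded once $\nabla^jf\in L^1\cap L^\infty$. Apply interior $W^{2,p}$ estimates to the $j$ times differentiated equation, in the coordinates of the next proof. They bound the local H\"older norms of $\nabla^{j+1}f$ by a power of $\br v$, uniformly for $t\ge1$. Interpolation with the moments turns this into rapid decay. A last interpolation gives the convergence to $M$.
\end{proof}

Integration by parts gives
\[
\cA_t\vp=\cD\vp+8\pi f\vp+A_{ij}*(\vp\,\partial_{ij}f),\qquad\cD=\bar A:\nabla^2+2\bar K\cdot\nabla .
\]
The coefficients and their derivatives are bounded, and the last two terms are bounded operators on $L^\infty$. So the backward problem has a unique bounded solution. We use $u=t_*-t$ as the time variable.

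\begin{lemma}\label{lem:localpar}
Let $r\le1$ and $B=B(y,r)$. Suppose that $\partial_ug=\cD g+8\pi fg+S$ on $\mathcal C=[\max(0,u-r^2),u]\times B$. Put $I=\one_{u\le r^2}\sum_{i\le6}r^i\sup_B|\nabla^ig(0)|$. Then
\begin{align*}
|g(u,y)|&\lesssim\br y^m\big(r^{-3}\|g\|_{L^\infty_uL^1_v(\mathcal C)}+\|S\|_{L^\infty_uL^2_v(\mathcal C)}+I\big),\\
r^j|\nabla^jg(u,y)|&\lesssim\br y^m\Big(\sup_{\mathcal C}|g|+\sum_{i<j}r^{2+i}\sup_{\mathcal C}|\nabla^iS|+I\Big),\qquad1\le j\le5 .
\end{align*}
\end{lemma}

\begin{proof}
Let $r'=cr\br y^{-3}$ with $c$ small. Use the coordinates $v=y+r'\bar A(u,y)^{1/2}v'$ and rescale time by $r'^2$. On the unit cylinder, the diffusion matrix then lies between $I/2$ and $2I$. The coefficients and their derivatives are bounded uniformly. If the cylinder meets time $0$, subtract $g(0)$ and extend by zero. The first estimate is now the local boundedness theorem for uniformly parabolic equations. The second is the interior $W^{2,p}$ estimate with large $p$, applied to the differentiated equations \cite[Chapters III and IV]{LSU}. Returning to the original variables costs a power of $\br y$.
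\end{proof}

For $q\ge2$ we shall use the barrier
\[
\Theta_u(v)=\frac{\br v^{q+6}}{(\br v^3+u)^2}.
\]
The function $\br v^{-q}\Theta_u$ is nondecreasing in $|v|$, and direct computation gives
\begin{equation}\label{eq:theta}
\begin{gathered}
|\nabla^j\Theta_u|\lesssim\br v^{-j}\Theta_u,\qquad0\le-\partial_u\Theta_u\le2\br v^{-3}\Theta_u,\qquad
\Theta_u\le\frac{\br v^{q+3a}}{(1+u)^a}\quad(0\le a\le2),\\
A(v):\nabla^2\Theta_u+2K(v)\cdot\nabla\Theta_u=-2|v|^{-3}v\cdot\nabla\Theta_u\le-2q\br v^{-3}\Theta_u .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{pro:dual}]
Let $\Pi$ be the orthogonal projection of $L^2(M)$ onto the collision invariants. Put $p=\Pi\vp$ and $g=\vp-p$. Then $\partial_up=\Pi\cA g$ and $\partial_ug=\cA g-\Pi\cA g$. The coefficients of $\Pi\cA g$ are integrals of $g$ against uniformly Schwartz functions.

\textbf{Step 1: Times $u\le2$.}
Kato's inequality, the bound $\sup_w\int|v-w|^{-1}\br v^{-4}dv<\infty$ and Gr\"onwall's inequality give $\int|\vp|\br v^{-4}\lesssim1$. Hence $S=A_{ij}*(\vp\,\partial_{ij}f)$ is bounded in $L^2$ on unit balls. Put $d=\min(1,\delta+\sqrt u+|v-x|)$. At $u=0$ we have $|\nabla^i\psi|\lesssim d^{-3-i}$ for $i\le6$. We claim that
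\[
|\nabla^j\vp|\lesssim\br v^md^{-3-j}\qquad(j\le5).
\]
For $j=0$ this is Lemma~\ref{lem:localpar} with $r=d/10$. Suppose that it holds up to order $i$. Split the convolution $S$ smoothly at distance $d/2$ from $v$. Put the derivatives on $\vp\nabla^2f$ and the cutoff in the near part, and on $A$ in the far part. This gives $|\nabla^iS|\lesssim\br v^md^{-1-i}$. Lemma~\ref{lem:localpar} then gives order $i+1$. The coefficients of $p$ are bounded by the weighted $L^1$ estimate, and $d^{-3-j}\lesssim\rho^{-j}\omega_\rho$. The bounds on $g$ follow.

\textbf{Step 2: Decay.}
We use a splitting in the spirit of \cite{CM}. In this step, $q\ge2$ is an absolute exponent such that $|g|\lesssim\br v^q$ for $u\in[1,2]$. Put
\[
a(u)=\sup_v\br v^{-q-6}|g(u,v)|,\qquad a^*(u)=\sup_{[u-1,u]}a,\qquad b(u)=\|g(u)\|_{L^2(M)} .
\]
The induction of Step 1 with $r=1/10$ gives, for $u\ge2$,
\begin{equation}\label{eq:astar}
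|\nabla^jg(u,v)|\lesssim\br v^ma^*(u)\qquad(j\le5).
\end{equation}
It remains to prove $a(u)\lesssim\br u^{-2}$. By the maximum principle and Gr\"onwall's inequality, $a$ grows at most by a constant factor on intervals of bounded length. So it suffices to treat $u\le t_*-T_0$, for a fixed large $T_0$. Let $X$ be the supremum of $\br u^2a(u)$ over $1\le u\le t_*-T_0$.

As $|v|\to\infty$, $\bar A=A(v)+O(|v|^{-2})$ and $\bar K=K(v)+O(|v|^{-3})$, uniformly in time. By \eqref{eq:theta}, there is $0\le\kappa\in C_c^\infty$ such that $\Theta_{u-u'}$ is a supersolution of $\partial_u-\cD+\kappa$ on $u\ge u'$, for every $u'$. We have
\[
|(\partial_u-\cD+\kappa)g|=|(\kappa+8\pi f)g+A_{ij}*(g\,\partial_{ij}f)-\Pi\cA g|\lesssim\br v^2\sup_y\br y^{-q-7}|g(y)| .
\]
For every $\varepsilon>0$ this supremum is at most $\varepsilon a^*+C_\varepsilon b$. Outside a large ball this is clear. Inside, interpolate between $L^2$ and the gradient bound in \eqref{eq:astar}. Duhamel's formula and the maximum principle give
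\begin{equation}\label{eq:a}
a(u)\lesssim\br u^{-2}+\int_2^u\br{u-u'}^{-2}\big(\varepsilon a^*(u')+C_\varepsilon b(u')\big)\,du' .
\end{equation}

Let $\cA_\infty$ be $\cA_t$ with $M$ in place of $f$. The coercivity estimate for the linearized Landau operator \cite{DeL,Guo} implies
\[
-\int g\,\cA_\infty g\,M\gtrsim\int\br v^{-3}g^2M\qquad\text{if }\Pi g=0 .
\]
By \eqref{eq:astar} and Lemma~\ref{lem:f}, $|\int g(\cA_t-\cA_\infty)g\,M|\le\varepsilon'(a^*)^2$ for $t\ge T_0$, where $\varepsilon'\to0$ as $T_0\to\infty$. Splitting at $|v|=R\ge1$, we get
\[
(b^2)'\le-cR^{-3}b^2+C(e^{-cR^2}+\varepsilon')(a^*)^2 .
\]
Therefore $\br u^4b^2\le C_R+CR^{15}(e^{-cR^2}+\varepsilon')X^2$. Inserting this in \eqref{eq:a} gives
\[
X\le C_{\varepsilon,R}+C\Big(\varepsilon+C_\varepsilon R^{15/2}(e^{-cR^2}+\varepsilon')^{1/2}\Big)X .
\]
Choose $\varepsilon$, then $R$, then $T_0$, so that the factor of $X$ on the right is at most $1/2$. Then $X\lesssim1$. The coefficients of $\partial_up$ are $O(\br u^{-2})$, so those of $p$ stay bounded.

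\textbf{Step 3: Time derivatives.}
We have $\partial_t\vp=-\cA g$ and $\partial_t^2\vp=\cA^2g-(\partial_t\cA)g$. Each application of $\cA$ or $\partial_t\cA$ costs two derivatives and a factor $\rho^{-2}$. For the convolution term, this follows from $\int|v-w|^{-1}\omega_\rho(w)\br w^{-4}dw\lesssim\rho^{-1}$.
\end{proof}

\section{Estimates for the particle system}\label{sec:particles}

\subsection{Concentration for random matchings}

We need the following inequality for a uniform perfect matching $\pi$ and positive weights $y_{ij}=y_{ji}$:
\begin{equation}\label{eq:haf}
\E\prod_{\{i,j\}\in\pi}y_{ij}\le\Big(\frac1{N(N-1)}\sum_{i\ne j}y_{ij}^2\Big)^{N/4}.
\end{equation}
This is a hafnian inequality of Roos \cite{Roos}. We include a proof by the heat flow method of Carlen, Lieb and Loss \cite{CLL}.

On the symmetric group let
\[
\mathcal LF(\sigma)=\sum_T\big(F(\sigma T)-F(\sigma)\big)=\sum_T\big(F(T\sigma)-F(\sigma)\big),
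\]
where $T$ runs over transpositions. For $a\le N/2$ put $F_a=e^{t\mathcal L}y^2_{\sigma(2a-1)\sigma(2a)}$, and let $G=\prod_aF_a^{1/2}$. The second form of $\mathcal L$ shows that $F_a$ depends only on $\sigma(2a-1)$ and $\sigma(2a)$. So passing from $\sigma$ to $\sigma T$ changes at most two factors of $G$. The arithmetic--geometric mean inequality gives
\[
\frac{G(\sigma T)}{G(\sigma)}-1\le\frac12\sum_a\Big(\frac{F_a(\sigma T)}{F_a(\sigma)}-1\Big).
\]
Thus $\mathcal LG\le\partial_tG$, and the mean of $G$ is nondecreasing. Comparing $t=0$ with $t=\infty$ proves \eqref{eq:haf}.

\begin{proof}[Proof of Lemma~\ref{lem:bern}]
Let $V_k=V\in\cG_k$ and $|a|\le N/(4B)$. Given the matching, the collisions are independent. Apply \eqref{eq:haf}, Jensen's inequality, and $e^x\le1+x+x^2$ for $|x|\le1$. We get
\[
\E[e^{aX_k}\mid V_k=V]\le\Big(\E_Ve^{2a(\Xi_k-\E_V\Xi_k)/N}\Big)^{N/4}\le e^{a^2\gamma_k/N}.
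\]
So $\exp\sum_{k<n}(aX_k-a^2\gamma_k/N)$ is a supermartingale. The maximal inequality with $|a|=\min(\sqrt{Ny/\Gamma},N/(4B))$ gives the first claim. Expanding at $a=0$ gives $\E X_k^2\le2\gamma_k/N$, and hence the second.
\end{proof}

\subsection{Time reversal}

\begin{proof}[Proof of Lemma~\ref{lem:reversal}]
Let $E=1+\int|v|^2f_0$ and $\mathcal B=\{\sum_i|V^i|^2\le EN\}$. Then $V_0\in\mathcal B$ w.o.p., and $\mathcal B$ is invariant. Let $\P_{\rm eq}$ be the law of the chain started uniformly in $\mathcal B$. Since $|\mathcal B|\le C^N$ and $f_0$ is bounded,
\begin{equation}\label{eq:dom}
\P(\,\cdot\,\cap\{V_0\in\mathcal B\})\le e^{C_0N}\P_{\rm eq}.
\end{equation}
A collision preserves $\bar v$ and $|z|$, and its transition density on the sphere is symmetric in $\hat z,\hat z'$. So for each matching, the step is reversible for Lebesgue measure. Under $\P_{\rm eq}$ the sequence $(V_{n_*},\pi_{n_*-1},\dots,\pi_0,V_0)$ therefore has the same law as the forward sequence. Reversing a collision preserves $\zeta$ and changes the sign of $\xi^\vp$.

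Put $J_k=S_k(\zeta\xi^{\vp_{k+1}})$ and $D_k(V)=\frac12\E_V(\zeta\xi^{\vp_k})$. The compensated increments of the forward and reversed chains are
\[
X_k^+=J_k-D_{k+1}(V_k),\qquad X_k^-=-J_k-D_{k+1}(V_{k+1}).
\]
Apply Lemma~\ref{lem:bern} under $\P_{\rm eq}$, with $y=(C_0+1)N$, to $\one_{\cG_k}(V_k)X_k^+$. Apply it also to $\one_{\cG_{k+1}}(V_{k+1})X_k^-$ in the reversed chain. By \eqref{eq:dom}, w.o.p. under $\P$ the sums of both sequences over every interval of indices are $O(\sqrt\Gamma+B)$.

Let $1\le n\le n_*\wedge\bar n$. Both indicators equal $1$ for $k\le n-2$, and
\[
2\sum_{k\le n-2}J_k=\sum_{k\le n-2}(X_k^+-X_k^-)+\sum_{k\le n-2}(D_{k+1}-D_k)(V_k)+D_0(V_0)-D_{n-1}(V_{n-1}).
\]
The terms involving $D$ are $O(B)$ in total, and $|J_{n-1}|\le B$.
\end{proof}

\subsection{Moments}

\begin{proof}[Proof of Proposition~\ref{pro:mom}]
For every $q$ we have $Y_q(V_0)\le1+\int\br v^qf_0$ w.o.p. Since $Y_2$ is conserved, this settles $q=2$. We pass from $q'\ge2$ to $q=q'+1/4$. In this proof, $\cG_k=\{Y_{q'}\le\Lambda_{q'},\,Y_q\le\Lambda\}$, and constants do not depend on $\Lambda\ge1$. Fix a grid index $n_*$ and put
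\[
u_k=t_{n_*}-t_k,\qquad\vp_k=\Theta_{u_k},\qquad\zeta=\one\{|z|\le\br{\bar v}^{-(q-1)/2}\}.
\]
We write $\Theta=\Theta_u$ and order each pair so that $|v|\ge|w|$. Then $[\Theta]_j\lesssim\br v^{-2}\Theta(v)$ for $j\ge2$.

\textbf{Step 1: The drift.}
Suppose first that $\br w\le\varepsilon\br v$ with $\varepsilon$ small. Then $\zeta=0$, and \eqref{eq:basic} gives $|(L_\tau-L_0)\Theta|\lesssim\br v^{-4}\Theta(v)$. In $L_0\Theta$, the terms with derivatives at $w$ are $O(\varepsilon^{q-2})\br v^{-3}\Theta(v)$. In the other terms, replacing $z$ by $v$ costs $O(\varepsilon)\br v^{-3}\Theta(v)$. Since $2q>4$, \eqref{eq:theta} allows us to fix $\varepsilon$ so that $L_\tau\Theta\le-4\br v^{-3}\Theta(v)$.

If $\br w>\varepsilon\br v$, then \eqref{eq:basic} gives
\[
(1-\zeta)|L_\tau\Theta|+4\br v^{-3}\Theta(v)\lesssim\br v^{(q-1)/2-2}\Theta(v)\lesssim\br v^{-27/8}\br w^{q'}\Theta(v).
\]
Hence, for all $v,w$ and a large $C$,
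\[
(1-\zeta)L_\tau\Theta\le H(v,w)+H(w,v),\qquad H(v,w):=\Theta(v)\big(-4\br v^{-3}+C\br v^{-27/8}\br w^{q'}\big).
\]
Here we used that $H(w,v)\ge0$ when $|v|\ge|w|$. Also $\vp_{k+1}-\vp_k\le2\tau\br v^{-3}\vp_{k+1}$. For $V\in\cG_k$ it follows that
\[
\tfrac12\E_V\big[(1-\zeta)\xi^{\vp_{k+1}}\big]+\br{\mu,\vp_{k+1}-\vp_k}
\le\tau\br{\mu,\vp_{k+1}(-2\br v^{-3}+C\br v^{-27/8})}\lesssim\tau\br{u_k}^{-2}.
\]
The sum over $k$ is bounded.

\textbf{Step 2: Close collisions.}
By \eqref{eq:theta}, $\Theta^2\le\br v^{2q+7/2}(1+u)^{-7/6}$. Thus \eqref{eq:basic} gives
\[
\zeta\,\E(\xi^\Theta)^2\lesssim\tau(1+u)^{-7/6}\br v^{q'}\br w^{q'},\qquad|\zeta\xi^\Theta|\lesssim1,
\qquad|\zeta\xi^{\partial_u\Theta}|\lesssim\frac{\br v^5}{(\br v^3+u)^3}\le(1+u)^{-4/3}.
\]
Lemma~\ref{lem:reversal} applies with $\Gamma+B\lesssim1$.

\textbf{Step 3: The remaining martingale.}
Let $h_0=N^{1/(2q)}$. By \eqref{eq:hmom}, $\P(|h|>h_0)\le C_p\tau h_0^{-p}$ for $p\ge3$. So w.o.p. no collision up to time $N^5+1$ has $|h|>h_0$. Put $\Xi_k=(1-\zeta)\xi^{\vp_{k+1}}\one_{|h|\le h_0}$. This truncation changes the total drift by at most $C_p\Lambda N^5h_0^{-p}$.

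On $\cG_k$ all speeds are at most $R=(N\Lambda)^{1/q}$. Hence $B\lesssim h_0R^{q-1}\le\Lambda N^{1-1/(2q)}$. The energy exchanged in a collision is $2w\cdot h-|h|^2$, so
\[
|\xi^\Theta|\lesssim(|w||h|+|h|^2)\br v^{-2}\Theta(v).
\]
Using this for $|z|\ge1$ and \eqref{eq:basic} for $|z|\le1$, we find $\E(\xi^\Theta)^2\lesssim\tau\br w^2\br v^{-4}\Theta(v)^2$. Therefore
\[
\gamma_k\lesssim\tau\br{u_k}^{-7/6}\Lambda R^{q-1/2},\qquad\Gamma\lesssim\Lambda^2N^{1-1/(2q)}.
\]
By Lemma~\ref{lem:bern} with $y=N^{1/(4q)}$, the martingale is w.o.p. $O(\Lambda N^{-1/(8q)})$.

Together, the three steps give w.o.p., for all grid indices and all $n\le n_*\wedge\bar n$,
\[
\br{\mu_n,\vp_n}\le C+C\Lambda N^{-1/(8q)}.
\]
For $u\le1$ we have $\Theta_u\ge\br v^q/4$. Choose $\Lambda$ large. For large $N$ we get $Y_q(V_n)\le\Lambda$ whenever $n\le\bar n$ and $t_n\le N^5$. With the induction hypothesis, this forces $t_{\bar n}>N^5$ w.o.p.
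\end{proof}

\subsection{Relaxation}

\begin{proof}[Proof of Proposition~\ref{pro:mix}]
The chain preserves $p=\frac1N\sum_iV^i$ and $e=\frac1N\sum_i|V^i-p|^2$. Let $p_0,e_0$ be the corresponding values for $f_0$. Then $\E(|p-p_0|^2+|e-e_0|^2)\lesssim1/N$, and w.o.p. $V_0$ lies in
\[
\mathcal E=\{|p-p_0|\le1,\ e_0/2\le e\le2e_0\}.
\]
Fix a sphere $\{p,e\text{ constant}\}$ in $\mathcal E$, with its uniform measure. Let $[F]_{ij}$ be the average of $F$ over the direction of $V^i-V^j$. The spectral gap theorem of Carlen, Carvalho and Loss \cite[Theorem 1.1, with $\alpha=2$ and $b=1$]{CCL} states that
\[
N\binom N2^{-1}\sum_{i<j}\int|V^i-V^j|^2(F-[F]_{ij})^2\ge c\,e\operatorname{Var}F,
\]
with $c>0$ independent of $N$.

The collision operator $P_{ij}$ of one pair acts on spherical harmonics of degree $l$ in $\hat z$ as multiplication by $\E\mathsf P_l(\cos\theta)$, where $\mathsf P_l$ is the Legendre polynomial. For $l\ge1$, Laplace's formula gives
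\[
|\mathsf P_l(\cos\theta)|\le\frac1\pi\int_0^\pi(1-\sin^2\theta\sin^2\phi)^{1/2}d\phi\le1-\tfrac14\sin^2\theta .
\]
On $\mathcal E$ we have $|z|\lesssim\sqrt N$, so $\E\sin^2\theta\gtrsim\tau N^{-5/2}|z|^2$ by Assumption~\ref{ass:beta}(c). Let $P$ be the transition operator of one step. The operators of a matching are commuting contractions. For $F$ of mean zero we deduce
\[
\|PF\|_2^2\le\binom N2^{-1}\sum_{i<j}\|P_{ij}F\|_2^2\le(1-c\tau N^{-7/2})\|F\|_2^2 .
\]
The volume of $\mathcal E$ and the $L^2$ norm of $f_0^{\otimes N}$ are at most $C^N$. For $t_n\ge N^5$, the law of $V_n$ restricted to $\mathcal E$ is therefore within $e^{CN-cN^{3/2}}$, in total variation, of its average over the spheres.

A uniform point on such a sphere is $U^i=p+\sqrt{e/\hat e}\,(G_i-\bar G)$. Here the $G_i$ are independent standard Gaussian vectors, with empirical mean $\bar G$, and $\hat e=\frac1N\sum_i|G_i-\bar G|^2$. The vectors $\tilde U^i=p_0+\sqrt{e_0/3}\,G_i$ are independent with law $M$, and
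\[
\frac1N\sum_i|U^i-\tilde U^i|^2=\big|p-p_0-\sqrt{e_0/3}\,\bar G\big|^2+\big(\sqrt e-\sqrt{e_0\hat e/3}\big)^2 .
\]
The expectation of the right side is $O(1/N)$, and the claim follows.
\end{proof}

\section{The remaining arguments}\label{sec:loose}

\subsection{Good configurations}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
The moment bound gives $|\chi_\delta*\nu(y)|\le C_q\delta^{-3}\br y^{-q}$. Take the geometric mean of this bound and $\alpha/\delta$, with weights $m/q$ and $1-m/q$. We get
\begin{equation}\label{eq:weighted}
|\chi_\delta*\nu(y)|\prec(\alpha/\delta)\br y^{-m}\qquad(\delta\in\mathbb D).
\end{equation}
On $\cG_k$ this holds with $\alpha=\ell$. Since $\mu(B(y,\ell))\lesssim\ell^3\chi_\ell*\mu(y)$, the measure $\mu$ is tame.

Put $U_\delta=-\frac12\int_0^{\delta^2}\chi_{\sqrt t}\,dt$. Then $\Delta U_\delta=\delta_0-\chi_\delta$, where $\delta_0$ is the Dirac mass, and $\int\br y^m|\nabla^jU_\delta|\lesssim\delta^{2-j}$ for $j\le1$. Convolution with a kernel of bounded moments preserves tameness. Thus $\nu^\sharp=\nabla\cdot(\nabla U_\ell*\nu)=\Delta(U_\ell*\nu)$ proves (i). With $\delta_*=\max\mathbb D>1/2$,
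\[
\nu^\flat=\chi_{\delta_*}*\nu+\nabla\cdot\sum_{\delta\in\mathbb D,\ \delta<\delta_*}\nabla U_{\sqrt3\delta}*\chi_\delta*\nu .
\]
The sum has $O(\log(2/\ell))$ terms, so \eqref{eq:weighted} proves (ii).

For $H\ge0$ and tame $\sigma\ge0$, averaging over balls gives
\[
\int H\,d\sigma\prec\int\Big(\sup_{B(y,\ell)}H\Big)\br y^{-m}dy .
\]
Apply this in both variables, or only in the first if $\sigma'$ has one of the stated densities. The weight $W$ varies by a bounded factor on scale $\ell$. Part (iii) follows from $\br v^{-4}\br w^{-4}\lesssim\br z^{-4}$ and $\int\omega_\rho^p\br v^{-4}\prec\rho^{3-3p}$.
\end{proof}

\subsection{The three scattering laws}\label{sec:verify}

We verify Assumption~\ref{ass:beta}. For small $s$, (c) follows from (a) and (b). On compact subsets of $(0,\infty)$ it follows by continuity. So (c) needs checking only as $s\to\infty$.

\emph{Takizuka--Abe.} With $T=\sqrt s|Z|$ we have $\theta\le2T$ and $1-\cos\theta=2T^2/(1+T^2)$. This gives (a). The operator $(s\partial_s)^j$ multiplies the density by a polynomial in $Z^2$, which gives (b). For large $s$, $\E\sin^2\theta\gtrsim\P(1\le T\le2)\gtrsim s^{-1/2}$.

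\emph{Nanbu.} Here $\E\cos\theta=e^{-2s}$, which gives (a), and
\[
\beta_s=\kappa(1-e^{-2\kappa})^{-1}e^{-\kappa(1-\cos\theta)}\sin\theta .
\]
By the inverse function theorem, $1/\kappa$ is smooth in $s\in[0,1]$ and equals $2s+O(s^2)$. Hence $(s\partial_s)^j\beta_s/\beta_s$ is a polynomial in $\kappa(1-\cos\theta)$ with bounded coefficients. This gives (b) for $s\le1$. For $s\ge1$, $\kappa$ and $\beta_s$ are smooth functions of $e^{-2s}\in[0,e^{-2}]$, and $\beta_s\to\frac12\sin\theta$. This gives (b) and (c).

\emph{SBM.} Again $\E\cos\theta=e^{-2s}$. For $s\le1$, (b) follows from the heat kernel bounds $|\partial_s^jp_s|\lesssim s^{-1-j}e^{-\theta^2/(Cs)}$ \cite{Dav}. For $s\ge1$, (b) and (c) follow from the expansion in spherical harmonics.

\subsection{Optimality of the first order}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $\psi\in C_c^\infty$ define a continuous cubic form on the Schwartz class by $T(g)=\br{Q(g,g)\otimes g,L_0\psi}$. Along a solution, $\frac{d^2}{dt^2}\br{f,\psi}=T(f)$. Put
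\[
D_\tau(g)=\frac1{2\tau}\br{g\otimes g,(L_\tau-L_0)\psi}-\frac12T(g).
\]
Let $t\le1$ and $n=\lfloor t/\tau\rfloor$. For $k<n$, $f_k-f_0$ is $O(t)$ in the Schwartz class. By Proposition~\ref{pro:dual} and interpolation, $\vp_{k+1}-\psi$ is $O(\sqrt t)$ in a polynomially weighted $C^4$ norm. Lemma~\ref{lem:kernel}(v) then gives $I_k^1=\tau(D_\tau(f_0)+O(\sqrt t))$. Taking expectations in \eqref{eq:expansion}, we get for $N\ge\tau^{-2}$
\begin{equation}\label{eq:bias}
\E\br{\nu_n,\psi}=\tau t_n\big(D_\tau(f_0)+O(\sqrt t)\big)+O(\tau^{1.01}).
\end{equation}

The part of $D_\tau$ that depends on the scheme is quadratic, and we show that it cannot cancel the cubic part. Choose a nonstationary solution and $\psi$ such that $\br{f,\psi}$ is not constant in time. Being bounded, this function is not affine. So $T\not\equiv0$, and $T(g_1)\ne0$ for some $g_1\in C_c^\infty$. Let $g=g_1-g_1(\cdot-y)$. Since $A$ and $K$ decay and $\psi$ has compact support, $T(g)\to T(g_1)$ as $|y|\to\infty$. Fix $y$ with $T(g)\ne0$, and note that $\int g=0$.

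For small $\varepsilon$, the four functions $\chi_1+j\varepsilon g$, $j=0,1,2,3$, satisfy Assumption~\ref{ass:f0}. The third difference of $D_\tau$ along them equals $-3\varepsilon^3T(g)$, for every $\tau$. So one of them satisfies $|D_\tau|\ge\frac38\varepsilon^3|T(g)|$ along a sequence $\tau\to0$. Take it as $f_0$, and fix $t$ small in \eqref{eq:bias}.
\end{proof}

\section{Conclusions}\label{sec:concl}

The Takizuka--Abe, Nanbu and spherical Brownian motion schemes approximate the homogeneous Landau--Coulomb equation with the optimal error $\tau+N^{-1/2}$, uniformly in time. The singularity is controlled through the reversibility of the collisions. The proof therefore needs no derivative estimates for the $N$-particle density and no lower bound on $f_0$.

Our results concern one species and conservative collisions. For collisions between different species, the symmetry in Lemma~\ref{lem:kernel}(v) is lost, and first order accuracy does not follow from our argument. The coupling with transport and self-consistent fields, as in a full particle-in-cell code, is also not treated here.

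\end{document}
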